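\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\exend}{\hfill$\Diamond$}

\begin{document}

\title{Digital sequences along cubic and quartic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

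\begin{abstract}
We show that every non-periodic digital function, in any base, has mean zero along any polynomial of degree three or four, with a power saving. This settles Gelfond's problem on the sum of digits of polynomial values for these two degrees in all bases. The estimate also holds for correlations of arbitrary order. In particular, the Thue--Morse and Rudin--Shapiro sequences are normal along the cubes and along the fourth powers. The proof linearizes the upper and the lower digits in two different directions, and removes the narrow band between them by resampling.
\end{abstract}

\keywords{Gelfond problem, sum of digits, Rudin--Shapiro sequence, normality, Gowers norms}
\subjclass[2020]{11A63, 11B85, 11K16, 11L07}

\maketitle

\section{Introduction}

In this work, we study \emph{digital sequences} along the values of a polynomial. The $n$th term of such a sequence is obtained by assigning a group element to each block of a fixed length in the base-$q$ expansion of $n$, and multiplying the results. The standard examples are the sum of digits $s_q(n)$ modulo $m$, the Thue--Morse sequence and the Rudin--Shapiro sequence; see \cite{AS}. In the third of his problems from 1968, Gelfond \cite{Gel} asked for the distribution of $s_q(P(n))$ modulo $m$, where $P$ is a polynomial with $P(\N_0)\subseteq\N_0$. One expects equidistribution whenever $\gcd(m,q-1)=1$. The difficulty is that, for $n<N$ and $\deg P=d$, the value $P(n)$ has $d$ times as many digits as $n$, and every one of them matters.

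Dartyge and Tenenbaum \cite{DT} showed that each residue class is attained with positive lower density. Mauduit and Rivat \cite{MR09} solved the problem for squares. For the Rudin--Shapiro sequence along squares and for normality along squares, see \cite{MR18,DMR19,Mul}. Drmota, Mauduit and Rivat \cite{DMR11} treated every degree, but only in prime bases that are large in terms of the degree. In small bases, the closest earlier result is due to Spiegelhofer \cite{Spi23}, who proved that the Thue--Morse sequence takes both of its values with frequency $\frac12$ along the cubes. To our knowledge, equidistribution was open for the Thue--Morse sequence along fourth powers and for the Rudin--Shapiro sequence along cubes, and normality was open for both sequences in every degree above two. We settle these questions in degrees three and four. Our method does not reach degree five.

The basic idea is the following. We cut the expansion of $P(n)$ into a bounded number of windows. If a shift of $n$ leaves a window unchanged, then one application of the Cauchy--Schwarz inequality removes that window, a device that goes back to \cite{MR09}. Where the digits depend \emph{linearly} on the variable, this can be repeated any number of times, and one ends up with a Gowers norm. This is the elimination method of M\"ullner and Spiegelhofer \cite{MS,Spi20}. We apply it to
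\[
P(n+v+Zk),
\]
where $v$ and $k$ are short variables and $Z$ is a power of $q$ slightly smaller than $N$. The digits below roughly $N^2$ are linear in $k$, as in \cite{Spi23}, while those above roughly $N^{d-2}$ are linear in $v$. For $d=4$, the two ranges miss each other only narrowly. The band between them is determined, for all $v$ and $k$ at once, by nine polynomial phases in $n$ at low precision. We remove it first, by resampling $n$ conditionally on these phases. If $k$ is much shorter than $v$, the two linear eliminations can then be carried out one after the other.

The paper is organized as follows. In Section~\ref{sec:digital}, we introduce digital functions, state the main estimate (Theorem~\ref{thm:main}) and bound the Gowers norms that are needed. For every polynomial $P$ of degree three or four with $P(\N_0)\subseteq\N_0$, the main estimate gives the following.
\begin{quote}
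\begin{itemize}
\item If $\gcd(m,q-1)=1$, then $s_q(P(n))$ is equidistributed modulo $m$.
\item The Thue--Morse and Rudin--Shapiro sequences are normal along $P(n)$.
\item In each case, the error term saves a power of $N$.
\end{itemize}
\end{quote}
Section~\ref{sec:linear} sets up the windows and proves an elimination result for linear phases, which holds for individual slopes under a Diophantine condition. In Section~\ref{sec:poly}, we remove the middle and the upper digits, verify this condition for the lower digits, and complete the proof. Section~\ref{sec:examples} contains the applications to specific sequences.

\section{Digital functions}\label{sec:digital}

\subsection{Definitions}
We write $\ee(t)=\exp(2\pi\mathrm{i}t)$, $\T=\R/\Z$ and $[V]=\{0,\dots,V-1\}$. The distance from $t$ to the nearest integer is $\|t\|$, and $\cC$ denotes complex conjugation. The base $q\geqslant2$ is fixed throughout.

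\begin{definition}
Let $b\geqslant1$ and let $w\colon\Z/q^b\Z\to S^1$ satisfy $w(0)=1$. The {\bf\em digital function} defined by $w$ is
\[
f(y)=\prod_{t\geqslant0}w\big(\lfloor y/q^t\rfloor\big),\qquad y\in\N_0 .
\]
If $w$ instead takes values in a finite abelian group $G$, with $w(0)$ the identity, we call the resulting map $\N_0\to G$ a {\bf\em digital sequence}.
\end{definition}

Since $b$ can always be increased, finitely many digital functions may be assumed to have the same block length $b$.

\begin{example}\label{ex:basic}
For $\theta\in\R$, the function $\ee(\theta s_q(y))$ is digital with $b=1$. The choice $q=2$, $\theta=\frac12$ gives the Thue--Morse sequence. For $q=b=2$, $w(3)=-1$ and $w=1$ otherwise, one obtains the Rudin--Shapiro sequence. \exend
\end{example}

It is convenient to pad the expansion with zeros on the right and put $\widetilde f(y)=f(q^{b-1}y)$. Then
\begin{equation}\label{eq:tilde}
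\widetilde f(y)=f(y)\prod_{t=1}^{b-1}w(q^ty),\qquad
\widetilde f(qy)=\widetilde f(y),\qquad
\widetilde f(y+q^nz)=\widetilde f(y)\widetilde f(z),
\end{equation}
where the last identity holds once $n$ is large in terms of $y$.

\begin{lem}\label{lem:periodic}
For a digital function $f$, the following are equivalent.
\begin{enumerate}
\item[(i)] $f$ is periodic.
\item[(ii)] $\widetilde f(y)=\ee(\theta y)$ for some $\theta$ with $(q-1)\theta\in\Z$.
\item[(iii)] $\widetilde f(y)=\ee(p(y))$ for some real polynomial $p$.
\end{enumerate}
\end{lem}

\begin{proof}
By the first identity in Eq.~\eqref{eq:tilde}, $f$ is periodic if and only if $\widetilde f$ is. In that case, the second identity shows that $\widetilde f$ has a period $D$ coprime to $q$. For large $n$ with $q^n\equiv1 \pmod D$, the third identity gives $\widetilde f(y+z)=\widetilde f(y)\widetilde f(z)$. Together with $\widetilde f(q)=\widetilde f(1)$, this proves (ii), which trivially implies (iii). If (iii) holds, then $p(qy)-p(y)$ is an integer for all $y\in\N_0$. Hence all non-constant coefficients of $p$ are rational, and $\widetilde f$ is periodic.
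\end{proof}

\subsection{Statement of results}
Our main result is the following correlation estimate. Its proof occupies Sections~\ref{sec:gowers}--\ref{sec:poly}.

\begin{theorem}\label{thm:main}
Let $d\in\{3,4\}$ and $r\geqslant0$. Let $P_0,\dots,P_r\in\Z[x]$ be polynomials of degree $d$ that have the same leading coefficient and map $\N_0$ into $\N_0$. Suppose that $P_0-P_j$ has degree $d-1$ for $1\leqslant j\leqslant r$. Let $f_0,\dots,f_r$ be digital functions in base $q$, where $f_0$ is not periodic. Then there is a $c>0$ such that
\[
\sum_{n<N}\prod_{j=0}^rf_j(P_j(n))=O(N^{1-c}).
\]
\end{theorem}

A sequence over a finite alphabet $G$ is {\bf\em normal} if, for each $m$, every word of length $m$ occurs in it with frequency $|G|^{-m}$.

\begin{coro}\label{coro:normal}
Let $g\colon\N_0\to G$ be a digital sequence such that $\chi\circ g$ is not periodic for any non-trivial $\chi\in\widehat G$. Let $P$ be a polynomial of degree $3$ or $4$ with $P(\N_0)\subseteq\N_0$. Then $(g(P(n)))_{n\geqslant0}$ is normal. More precisely, for each $m\geqslant1$ there is a $c>0$ such that, for all $g_0,\dots,g_{m-1}\in G$,
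\[
\#\big\{n<N : g(P(n+j))=g_j\text{ for }0\leqslant j<m\big\}=\frac{N}{|G|^m}+O(N^{1-c}).
\]
\end{coro}

\begin{proof}
By orthogonality, it suffices to bound $\sum_{n<N}\prod_j\chi_j(g(P(n+j)))$ when some $\chi_j$ is non-trivial. Since $24P\in\Z[x]$, each $P(24x+t)$ with $t\in\N_0$ lies in $\Z[x]$. These polynomials have a common leading coefficient, and any two of them differ by a polynomial of degree $\deg P-1$. We split the sum into residue classes modulo $24$, label the factors so that $f_0$ comes from a non-trivial character, and apply Theorem~\ref{thm:main}.
\end{proof}

\subsection{Gowers uniformity}\label{sec:gowers}
For $\varphi\colon\Z/Q\Z\to\mathbb C$, the Gowers norm of order $s\geqslant2$ is given by
\[
\|\varphi\|_{U^s}^{2^s}=\E_{x,h_1,\dots,h_s\in\Z/Q\Z}\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}\varphi(x+\omega\cdot h).
\]
If a different function is placed at each vertex $\omega$, the modulus of the average is at most the product of their $U^s$-norms. This is the Gowers--Cauchy--Schwarz inequality; see \cite[Sec.~11.1]{TV}.

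The next lemma is a variant of results of Konieczny \cite{Kon}; see also \cite{BKM}. We include a proof along the same lines.

\begin{lem}\label{lem:gowers}
Suppose that the digital function $f$ defined by $w$ is not periodic. For $\ell\geqslant1$, let $Q=q^{\ell+b-1}$ and consider $\varphi(z)=\prod_{t<\ell}w(\lfloor z/q^t\rfloor)$ on $\Z/Q\Z$. For each $s\geqslant2$, there is a $c_s>0$ such that $\|\varphi\|_{U^s}\ll q^{-c_s\ell}$.
\end{lem}

\begin{proof}
There is an $x_0\in\N_0$ with
\[
\zeta:=\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}\widetilde f(x_0+|\omega|)\neq1 .
\]
Otherwise $\widetilde f$ would be a polynomial phase of degree less than $s$, contrary to Lemma~\ref{lem:periodic}.

We read the digits of $x,h_1,\dots,h_s$ simultaneously, starting with the least significant ones. The state of this process records, for each $\omega$, the current carry in the addition $x+\omega\cdot h$, which lies in $\{0,\dots,s\}$, together with the last $b-1$ digits produced. After the first $b-1$ steps, each of the remaining $\ell$ steps completes one block of length $b$ at every vertex. It contributes a weight of modulus one that depends only on the state and on the digits read. Let $\mathcal M$ be the transition matrix of this finite Markov chain, with each transition multiplied by its weight. Then $\|\varphi\|_{U^s}^{2^s}$ is at most the largest absolute row sum of $\mathcal M^\ell$.

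A sufficiently long run of zeros leads from any state to the zero state. From there, reading $(x_0,1,\dots,1)$ followed by enough zeros leads back to the zero state with weight $\zeta$, whereas reading only zeros gives weight $1$. We thus obtain two input words of a common length $n$ that lead from every state to the zero state, with weights whose ratio is $\zeta$. Every absolute row sum of $\mathcal M^n$ is therefore at most $1-q^{-(s+1)n}(2-|1+\zeta|)<1$, and the claim follows.
\end{proof}

\section{Windows and linear phases}\label{sec:linear}

From now on, we fix the data of Theorem~\ref{thm:main}. Let $a\geqslant 1$ be the common leading coefficient, and let $f_j$ be defined by $w_j\colon\Z/q^b\Z\to S^1$. Implied constants may depend on these data, and $N$ is assumed to be large. We put
\[
L=10^7,\qquad \ell=\Big\lfloor\frac{\log_qN}{L}\Big\rfloor,\qquad X=q^\ell,\qquad Q=q^{b-1}X,\qquad \eps=X^{-\eta}.
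\]
Thus $N\asymp X^L$ and $Q\asymp X$, and $Q$ divides $X^2$. The constant $\eta\in(0,\frac12]$ will be chosen at the very end. None of the numerical exponents has been optimized.

\subsection{Standard estimates}
We use Weyl's inequality in the following form. The denominator of a rational number always refers to its reduced form.

\begin{lem}\label{lem:weyl}
Let $I$ be an interval of integers and let $X^{1/2}\leqslant Y\leqslant|I|\leqslant5N$. Let $p$ be a real polynomial of degree $\kappa\in\{1,2,3,4\}$ whose leading coefficient is rational, with denominator $D'$. If $Y\ll D'\ll|I|^\kappa/Y$, then $|\E_{n\in I}\,\ee(p(n))|\ll Y^{-1/9}$.
\end{lem}

\begin{proof}
For $\kappa=1$, sum the geometric series. For $\kappa\geqslant2$ and any $\delta>0$, the average is
$O_\delta\big(|I|^\delta(1/D'+1/|I|+D'/|I|^\kappa)^{2^{1-\kappa}}\big)$ by \cite[Lemma~2.4]{Vau}. This suffices because $|I|\ll Y^{2L}$.
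\end{proof}

Let $\Gamma_R(t)=\sum_{|m|<R}(1-|m|/R)\,\ee(mt)$ be the Fej\'er kernel. It is non-negative, it satisfies $\Gamma_R(t)\ll1/(R\|t\|^2)$, and $\Gamma_R(t)\gg R$ for $\|t\|\leqslant1/(2R)$. In particular, for a random variable $t\in\T$, a point $t_0\in\T$ and $0<\rho\leqslant\frac12$, one has
\begin{equation}\label{eq:smallball}
\PP\big(\|t-t_0\|\leqslant\rho\big)\ll\rho\sum_{|g|<1/\rho}|\E\,\ee(gt)|.
\end{equation}

Next, let $u_1,\dots,u_s$ be independent random integers. Let $(u^0_p)_p$ and $(u^1_p)_p$ be two independent copies of this family, and write $u^\omega=\sum_pu_p^{\omega_p}$ for $\omega\in\{0,1\}^s$. For any bounded function $\Psi$, applying the Cauchy--Schwarz inequality $s$ times gives
\begin{equation}\label{eq:box}
\big|\E\,\Psi(u_1+\dots+u_s)\big|^{2^s}\leqslant\E\prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}\Psi(u^\omega).
\end{equation}

\subsection{Windows}
A {\bf\em step function} is a function on $\T$ of the form $F(t)=\varphi(\lfloor Qt\rfloor)$, where $\varphi\colon\Z/Q\Z\to S^1$. For such a function,
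\begin{equation}\label{eq:stable}
\|t-t'\|\leqslant\eps/Q\quad\text{and}\quad\|Qt\|>\eps\qquad\Longrightarrow\qquad F(t)=F(t').
\end{equation}
Let $F_j$ be the step function given by $\varphi_j(z)=\prod_{t<\ell}w_j(\lfloor z/q^t\rfloor)$. For $y\in\Z$, we define the {\bf\em windows} $\Phi_{j,i}$ and their product $\Phi$ by
\[
\Phi_{j,i}(y)=F_j\Big(\frac{P_j(y)}{QX^i}\Big),\qquad \Phi(y)=\prod_{j=0}^r\prod_{i=0}^{dL}\Phi_{j,i}(y).
\]
For $n\in[N]$, one has $0\leqslant P_j(n)<X^{dL+1}$ and hence $\Phi(n)=\prod_jf_j(P_j(n))$. Our task is to estimate
\[
S=\E_{n\in[N]}\Phi(n).
\]

We call an integer $y$ {\bf\em critical} if $\|P_j(y)/X^i\|\leqslant\eps$ for some $j$ and some $1\leqslant i\leqslant dL$. These are the points at which a small perturbation may send a carry into a window.

\begin{lem}\label{lem:critical}
There are $O(\eps^{1/9}N)$ critical integers in $[-2N,2N]$.
\end{lem}

\begin{proof}
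Let $1\leqslant i<dL$ and $0<|g|<1/\eps$. The denominator of $ga/X^i$ lies between $X^{1/2}/a$ and $N^d/X$. By Eq.~\eqref{eq:smallball} and Lemma~\ref{lem:weyl}, the proportion of $y$ with $\|P_j(y)/X^i\|\leqslant\eps$ is $O(\eps+X^{-1/18})=O(\eps^{1/9})$. For $i=dL$, the condition implies $|P_j(y)-mX^{dL}|\leqslant\eps N^d$ for one of $O(1)$ integers $m$. Then $y$ lies within $\eps^{1/d}N$ of a complex root of $P_j-mX^{dL}$.
\end{proof}

\subsection{Bohr shifts}
We need random shifts that almost preserve prescribed linear phases. Let $\tau_V$ be the law of the difference of two independent uniform elements of $[V]$. Its Fourier transform satisfies $0\leqslant\widehat\tau_V(t)\leqslant\min\{1,(2V\|t\|)^{-2}\}$.

\begin{definition}
Let $\theta=(\theta_t)_t$ be a finite family of real numbers. A {\bf\em Bohr shift} for $\theta$, of length $V$ and order $R$, is a random integer $u$ with law
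\[
\nu(u)=\frac1{\mathcal Z}\,\tau_V(u)\prod_t\Gamma_R(u\theta_t),
\]
where $\mathcal Z$ is the normalizing constant.
\end{definition}

\begin{lem}\label{lem:bohr}
A Bohr shift satisfies $|u|<V$ and has the following properties.
\begin{enumerate}
\item[(a)] For each $t$ and each $\rho\geqslant1/R$, one has $\PP(\|u\theta_t\|>\rho)\ll1/(R\rho)$.
\item[(b)] For each function $\Psi$ on $\Z$, one has
\[
|\E\,\Psi(u)|\leqslant\sum_{|m|_\infty<R}\Big|\sum_{x}\tau_V(x)\Psi(x)\,\ee(x\,m\cdot\theta)\Big|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Expanding the kernels gives $\mathcal Z=\sum_{|m|_\infty<R}\gamma_m\widehat\tau_V(m\cdot\theta)$, with $0\leqslant\gamma_m\leqslant1$ and $\gamma_0=1$. All terms are non-negative, so $\mathcal Z\geqslant1$, and the same expansion proves (b).

For (a), put $\tau'(x)=\tau_V(x)\prod_{t'\neq t}\Gamma_R(x\theta_{t'})$. For every $\beta$, one has $\sum_x\tau'(x)\Gamma_R(x\theta_t-\beta)\leqslant\mathcal Z$, since the shift by $\beta$ only multiplies the above terms by unimodular numbers. Hence the set of $x$ for which $x\theta_t$ lies in a given arc of length $1/R$ has $\tau'$-mass $O(\mathcal Z/R)$. Covering $\{\beta:\|\beta\|>\rho\}$ by such arcs and using the decay of $\Gamma_R$, we obtain
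$\PP(\|u\theta_t\|>\rho)\ll\sum_{n\geqslant0}(R\rho+n)^{-2}\ll1/(R\rho)$.
\end{proof}

\subsection{Elimination along linear phases}
We now prove a version of the elimination argument of \cite{Spi20} that involves no averaging over the slopes. One factor is distinguished, and its slope has to be compared with only one other slope at a time. We put
\[
K=X^7\qquad\text{and}\qquad R_0=\lceil Q/\eps^2\rceil\ll X^2 .
\]

\begin{prop}\label{prop:linear}
Let $s\geqslant1$, let $G_0,\dots,G_s$ be step functions with $G_0(t)=\varphi(\lfloor Qt\rfloor)$, and let $\alpha_p,\beta_p\in\R$ for $0\leqslant p\leqslant s$. Assume that, for some $B\geqslant1$, the following hold.
\begin{enumerate}
\item[\textbf{(D1)}] $\|h\alpha_0\|>X^{-4}$ for all integers $0<|h|\leqslant Q^2$.
\item[\textbf{(D2)}] For each $p\geqslant1$, at most $B$ integers $h$ with $|h|<Q$ satisfy $\|h\alpha_0+h'\alpha_p\|\leqslant X^{-4}$ for some integer $h'$ with $|h'|<R_0$.
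\end{enumerate}
Let $\Delta K$ be the number of integers $|k|\leqslant2K$ such that $\|Q(\alpha_pk+\beta_p)\|\leqslant\eps$ for some $p$. Then
\[
\Big|\E_{k\in[K]}\prod_{p=0}^sG_p(\alpha_pk+\beta_p)\Big|^{2^s}\ll_s\eps+\Delta+B^{s/2}\|\varphi\|_{U^{s+1}}^{2^s}.
\]
\end{prop}

\begin{proof}
For $1\leqslant p\leqslant s$, take independent Bohr shifts $u_p$ for $\alpha_p$, of length $X^6$ and order $R_0$. Replacing $k$ by $k+u_1+\dots+u_s$ changes the average by $O_s(1/X)$. By H\"older's inequality and Eq.~\eqref{eq:box}, it suffices to bound
\[
\E\prod_{p=0}^s\ \prod_{\omega\in\{0,1\}^s}\cC^{|\omega|}G_p\big(\alpha_p(k+u^\omega)+\beta_p\big).
\]
By Lemma~\ref{lem:bohr}(a), outside an event of probability $O_s(\eps+\Delta)$, we have $\|\alpha_p(u_p^1-u_p^0)\|\leqslant\eps/Q$ for all $p\geqslant1$, and none of the integers $k+u^\omega$ is counted in $\Delta K$. By Eq.~\eqref{eq:stable}, the factors involving $G_p$ with $p\geqslant1$ then cancel in pairs along the $p$th direction of the cube. We may thus drop all of them, at the cost of an error $O_s(\eps+\Delta)$.

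For fixed shifts, the remaining product is a function of $\alpha_0k\in\T$ of total variation $O_s(Q)$. By \textbf{(D1)} and the Erd\H{o}s--Tur\'an inequality, the sequence $(\alpha_0k)_{k\in[K]}$ has discrepancy $O(Q^{-2}+X^4K^{-1}\log X)=O(X^{-2})$. By Koksma's inequality (see \cite[Ch.~2]{KN} for both), the average over $k$ is $I(\delta)+O_s(1/X)$, where $\delta_p=\alpha_0(u_p^1-u_p^0)$ and
\[
I(\delta)=\int_\T\prod_\omega\cC^{|\omega|}G_0(t+\omega\cdot\delta)\,\mathrm dt .
\]

Let $g_p=\lfloor Q\delta_p\rfloor\in\Z/Q\Z$. If $|h|<Q$ is not one of the exceptional integers in \textbf{(D2)}, then Lemma~\ref{lem:bohr}(b) gives $|\E\,\ee(h\alpha_0u_p)|\ll R_0X^{-4}\ll X^{-2}$. By Eq.~\eqref{eq:smallball}, each value of $g_p$ therefore has probability $O(B/Q)$. Moreover, $g_1,\dots,g_s$ are independent.

Splitting $Qt$ into its integer part $z$ and its fractional part, we find
\[
|I(\delta)|^2\leqslant\sum_{(c_\omega)}\Big|\E_{z\in\Z/Q\Z}\prod_\omega\cC^{|\omega|}\varphi(z+\omega\cdot g+c_\omega)\Big|^2,
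\]
where the sum runs over all families of carries $c_\omega\in\{0,\dots,s\}$. If $g$ were uniform on $(\Z/Q\Z)^s$, the mean of each summand would be an average over $(s+1)$-dimensional cubes with a translate of $\varphi$ at each vertex. It would thus be at most $\|\varphi\|_{U^{s+1}}^{2^{s+1}}$. The actual law of $g$ has density $O_s(B^s)$, so $\E|I(\delta)|\ll_sB^{s/2}\|\varphi\|_{U^{s+1}}^{2^s}$.
\end{proof}

\section{From polynomial phases to linear phases}\label{sec:poly}

\subsection{Three ranges of digits}
We put
\[
\mu=L-8,\qquad M=X^{1000},\qquad A=X^{1001},
\]
and let $n\in[N]$, $v\in[A]$ and $k\in[K]$ be independent and uniform. Since $A+X^\mu K\ll N/X$, one has
\begin{equation}\label{eq:start}
S=\E\,\Phi(n+v+X^\mu k)+O(1/X).
\end{equation}
Let $i_1=2\mu-1$ if $d=3$, and $i_1=2L+2003$ if $d=4$. We call $\Phi_{j,i}$ a {\bf\em lower} window if $i\leqslant2\mu-2$, an {\bf\em upper} window if $i\geqslant i_1$, and a {\bf\em middle} window otherwise. There are no middle windows when $d=3$. These ranges are chosen so that
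\begin{equation}\label{eq:ranges}
QX^i\mid X^{2\mu}\ \text{ for lower windows},\qquad A^2N^{d-2}\ll X^{i-1}\ \text{ for upper windows}.
\end{equation}

\subsection{The middle and the upper windows}\label{sec:remove}
We first construct a pair $(n_0,n_1)$ of uniform elements of $[N]$. For $d=3$, they are independent. For $d=4$, put
\[
Y_0=X^{2L+2004},\qquad Y_1=Y_0/X^\mu=X^{L+2012},\qquad Y_2=Y_0/X^{2\mu}=X^{2020},
\]
and consider the nine phases
\[
\psi(n)=\big(n^\kappa/Y_t\big)_{0\leqslant t\leqslant2,\ 1\leqslant\kappa\leqslant4-t}\in\T^9 .
\]
Let $z=\psi(n)+\zeta$, where the coordinates of $\zeta$ are independent of each other and of $n$, and have density $\Gamma_H$ with $H=X^{6001}$. Given $z$, let $n_0$ and $n_1$ be two independent samples from the conditional law of $n$. Both $(n_0,z)$ and $(n_1,z)$ have the law of $(n,z)$, so the decay of $\Gamma_H$ gives
\begin{equation}\label{eq:close}
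\PP\big(\|\psi(n_0)-\psi(n_1)\|_\infty>2X^{-6000}\big)\ll1/X .
\end{equation}
To treat both degrees together, we let $z$ be constant when $d=3$.

Next, consider the triples $\lambda=(\sigma,j,i)$ with $\sigma\in\{0,1\}$ and $\Phi_{j,i}$ an upper window. Their number $J$ depends only on $r$ and $d$. For each of them, write
\begin{equation}\label{eq:theta}
\frac{P_j'(n_\sigma+X^\mu k)}{QX^i}=\sum_{t=0}^3\theta_{\lambda,t}\,k^t
\end{equation}
as a polynomial in $k$. Given $n_0$ and $n_1$, let $u_\lambda^0$ and $u_\lambda^1$ be Bohr shifts for $(\theta_{\lambda,t})_{0\leqslant t\leqslant3}$, of length $M$ and order $X^{25}$. We take these $2J$ shifts to be conditionally independent, and $v$ and $k$ to be independent of everything else. For $\sigma\in\{0,1\}$ and $\omega\in\{0,1\}^J$, put
\[
x_\omega=v+u^\omega\qquad\text{and}\qquad y_{\sigma,\omega}=n_\sigma+x_\omega .
\]

Although the shifts depend on $n_0$ and $n_1$, the longer variable $v$ hides this dependence at each single vertex.

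\begin{lem}\label{lem:marginal}
Let $x$ be $x_\omega$, or $x_\omega$ with one of its shifts omitted. The law of $(n_0,n_1,x)$ is at most $5$ times the law of $(n_0,n_1,\bar x)$, where $\bar x$ is independent of $(n_0,n_1)$ and uniform on $[-2A,2A]\cap\Z$. In particular, each value of $n_\sigma+x$ has probability at most $5/N$.
\end{lem}

\begin{proof}
One has $|x|\leqslant A+JM\leqslant2A$. Given $n_0$, $n_1$ and all the shifts, each value of $x$ has probability at most $1/A$.
\end{proof}

\begin{prop}\label{prop:remove}
Let $\Phi_{\mathrm{low}}$ be the product of the lower windows. Then
\[
|S|^{2^{J+1}}\ll\Big|\E\prod_{\sigma,\omega}\cC^{\sigma+|\omega|}\Phi_{\mathrm{low}}(y_{\sigma,\omega}+X^\mu k)\Big|+\eps^{1/9}.
\]
\end{prop}

\begin{proof}
We condition on $z$, $v$ and $k$ in Eq.~\eqref{eq:start} and apply the Cauchy--Schwarz inequality. This gives
\[
|S|^2\leqslant\E\,\Phi(n_0+v+X^\mu k)\,\overline{\Phi(n_1+v+X^\mu k)}+O(1/X).
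\]
Replacing $v$ by $v+\sum_\lambda u_\lambda^0$ costs $O(JM/A)=O(1/X)$. We apply H\"older's inequality and then Eq.~\eqref{eq:box}, conditionally on $n_0$, $n_1$, $v$ and $k$, and obtain
\[
|S|^{2^{J+1}}\ll\E\prod_{\sigma,\omega}\cC^{\sigma+|\omega|}\Phi(y_{\sigma,\omega}+X^\mu k)+1/X .
\]
By Lemmas~\ref{lem:critical}, \ref{lem:bohr}(a) and \ref{lem:marginal} and by Eq.~\eqref{eq:close}, the following statements hold outside an event of probability $O(\eps^{1/9})$.
\begin{itemize}
\item None of the integers $y_{\sigma,\omega}+X^\mu k$ is critical.
\item $\|u_\lambda^0\theta_{\lambda,t}\|\leqslant X^{-24}$ and $\|u_\lambda^1\theta_{\lambda,t}\|\leqslant X^{-24}$ for all $\lambda$ and $t$.
\item If $d=4$, then $\|\psi(n_0)-\psi(n_1)\|_\infty\leqslant2X^{-6000}$.
\end{itemize}
It suffices to show that the middle and the upper windows cancel whenever these statements hold.

Let $\Phi_{j,i}$ be a middle window, so that $d=4$ and $2L-17\leqslant i\leqslant2L+2002$. Expand $P_j(n+x_\omega+X^\mu k)/Y_0$ in powers of $n$, $x_\omega$ and $k$. The terms of degree at least three in $k$ are integers. Each of the other terms that involve $n$ is a coordinate of $\psi(n)$, multiplied by an integer of size $O(A^3)$. Since $Y_0/(QX^i)$ is an integer not exceeding $X^{2020}$, it follows that
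\[
\Big\|\frac{P_j(y_{0,\omega}+X^\mu k)-P_j(y_{1,\omega}+X^\mu k)}{QX^i}\Big\|\ll X^{2020+3003-6000}.
\]
This is less than $\eps/Q$. By Eq.~\eqref{eq:stable}, the two copies of $\Phi_{j,i}$ at $(0,\omega)$ and $(1,\omega)$ cancel.

Now let $\lambda=(\sigma,j,i)$ belong to an upper window, and let $\omega$ and $\omega'$ differ only in the coordinate $\lambda$. By Taylor's formula,
\[
P_j(y_{\sigma,\omega}+X^\mu k)-P_j(y_{\sigma,\omega'}+X^\mu k)=\pm(u_\lambda^1-u_\lambda^0)\,P_j'(n_\sigma+X^\mu k)+O(A^2N^{d-2}).
\]
We divide by $QX^i$ and use Eqs.~\eqref{eq:ranges} and \eqref{eq:theta}. The result is within $O(X^{-24}K^3+1/(QX))=O(1/(QX))$ of an integer, which is again less than $\eps/Q$. Hence the two copies of $\Phi_{j,i}$ at $(\sigma,\omega)$ and $(\sigma,\omega')$ cancel.
\end{proof}

\subsection{The slopes of the lower windows}\label{sec:slopes}
One has $P_j(y+X^\mu k)\equiv P_j(y)+X^\mu P_j'(y)k\pmod{X^{2\mu}}$. By Eq.~\eqref{eq:ranges}, every lower window therefore satisfies
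\begin{equation}\label{eq:linearized}
\Phi_{j,i}(y+X^\mu k)=F_j\Big(\frac{P_j'(y)}{D_i}\,k+\frac{P_j(y)}{QX^i}\Big),\qquad\text{where }D_i=QX^{i-\mu}.
\end{equation}
For $i\leqslant\mu-2$, this does not depend on $k$. The other factors in Proposition~\ref{prop:remove} are indexed by the quadruples $(\sigma,\omega,j,i)$ with $\mu-1\leqslant i\leqslant2\mu-2$. For these, $D_i$ is a power of $q$ with $1\leqslant D_i\leqslant N$. We number the quadruples by $p=0,\dots,s$, where $s$ depends only on $r$ and $d$, and we write
\[
\alpha_p=P_j'(y_{\sigma,\omega})/D_i
\]
for the corresponding slopes. The index $p=0$ is given to the quadruple $(0,0,0,i_*)$, where
\[
i_*=\mu+999\ \text{ if }d=3,\qquad i_*=\mu+L/2\ \text{ if }d=4 .
\]
We abbreviate $D=D_{i_*}$. Thus $D\asymp M$ if $d=3$, and $D\asymp XN^{1/2}$ if $d=4$.

We have to show that the previous steps have not accidentally cancelled this distinguished window as well. The next lemma says that its slope is not controlled by the Bohr conditions, nor by the observation $z$.

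\begin{lem}\label{lem:fresh}
Let $h$ be an integer with $0<|h|\ll X^6$, and put $E(y)=\ee(hP_0'(y)/D)$.
\begin{enumerate}
\item[(a)] The function $\Lambda(y)=\sup_{\theta\in\R}|\E_{u\in[M]}E(y+u)\,\ee(\theta u)|$ has mean $O(X^{-104})$ over the integers $|y|\leqslant2N$.
\item[(b)] For every fixed integer $x$, one has $\E\,\big|\E[E(n_0+x)\mid z]\big|\ll X^{-4}$, uniformly in $x$.
\end{enumerate}
\end{lem}

\begin{proof}
If $d=3$, both claims concern quadratic Weyl sums, of length $M$ or $N$, with leading coefficient $3ah/D$. Its denominator is $\gg X^{994}$ and $\ll X^{1000}$, so Lemma~\ref{lem:weyl} with $Y=X^{990}$ gives the bound $O(X^{-110})$. From now on, let $d=4$.

(a) A trigonometric polynomial $T$ with frequencies in $[M]$ satisfies $\|T\|_\infty^4\leqslant2M\|T\|_4^4$, as one sees by applying the Cauchy--Schwarz inequality to $T^2$. Hence
\[
\Lambda(y)^4\leqslant\frac2{M^3}\sum_{u,t,t'}E(y+u)\,\overline{E(y+u+t)}\,\overline{E(y+u+t')}\,E(y+u+t+t'),
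\]
where $u$, $u+t$, $u+t'$ and $u+t+t'$ lie in $[M]$. The phase of each summand is linear in $y$, with slope $24ahtt'/D$. If $tt'\neq0$, the modulus of this slope lies between $1/D$ and $\frac12$, and the mean of the summand over $y$ is $O(D/N)$. The mean of $\Lambda^4$ is therefore $O(1/M+D/N)=O(1/M)$, so that of $\Lambda$ is $O(X^{-250})$.

(b) Expanding the density of $\zeta$ into its Fourier series, we get
\[
\E\,\big|\E[E(n_0+x)\mid z]\big|\leqslant\sum_{m\in\Z^9,\ |m|_\infty<H}\big|\E_{n\in[N]}E(n+x)\,\ee(m\cdot\psi(n))\big|.
\]
Write $m_{\kappa,t}$ for the coordinate of $m$ that belongs to $n^\kappa/Y_t$. If $m_{4,0}\neq0$, the phase is a quartic polynomial in $n$ with leading coefficient $m_{4,0}/Y_0$. Otherwise it is a cubic polynomial with leading coefficient
\[
\frac{4ah}{D}+\frac{m_{3,0}}{Y_0}+\frac{m_{3,1}}{Y_1},
\]
in which the first term dominates. In either case, the leading coefficient is non-zero, has modulus at most $N^{-1/3}$, and lies in $Y_0^{-1}\Z$. Its denominator is thus between $N^{1/3}$ and $N^{5/2}$. By Lemma~\ref{lem:weyl}, the whole sum is $O(H^9N^{-1/27})=O(X^{54009-L/27})$, which is more than enough.
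\end{proof}

Windows of the same integer do satisfy exact linear relations. Let $p\geqslant1$ correspond to $(\sigma,\omega,j,i)$. We call a pair of integers $(h,h')$ {\bf\em forced} for $p$ if $(\sigma,\omega,j)=(0,0,0)$ and $h/D+h'/D_i=0$. All other relations are unlikely.

\begin{lem}\label{lem:relation}
Let $p\geqslant1$, $0<|h|\leqslant Q^2$ and $|h'|<R_0$. If $(h,h')$ is not forced for $p$, then
\[
\PP\big(\|h\alpha_0+h'\alpha_p\|\leqslant X^{-4}\big)\ll X^{-4}.
\]
\end{lem}

\begin{proof}
By Eq.~\eqref{eq:smallball}, it suffices to prove that
\begin{equation}\label{eq:goal}
\big|\E\,\ee\big(g(h\alpha_0+h'\alpha_p)\big)\big|\ll X^{-4}\qquad\text{for }0<|g|<X^4 .
\end{equation}
Before doing so, we are free to replace the underlying law by one that dominates it up to a constant factor. We use Lemma~\ref{lem:fresh} with $gh$ in place of $h$, and distinguish three cases for the quadruple $(\sigma,\omega,j,i)$ of $p$.

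\emph{Case 1: $\omega\neq0$.} Choose $\lambda$ with $\omega_\lambda=1$, and put $y'=y_{0,0}-u_\lambda^0$. Neither $y'$ nor $\alpha_p$ involves $u_\lambda^0$. We average over this shift first and apply Lemma~\ref{lem:bohr}(b), in which the sum has $O(X^{100})$ terms. Since $\tau_M$ is an average of uniform measures on intervals of length $M$, the left-hand side of Eq.~\eqref{eq:goal} is
\[
\ll X^{100}\,\E\,\E_{u'\in[M]}\Lambda(y'-u').
\]
This is $O(X^{-4})$ by Lemmas~\ref{lem:marginal} and \ref{lem:fresh}(a).

\emph{Case 2: $\omega=0$ and $\sigma=1$.} The event depends only on $n_0$, $n_1$ and $x_0$. By Lemma~\ref{lem:marginal}, we may take $x_0$ to be independent of $(n_0,n_1)$, and then fix its value. Now $\alpha_0$ and $\alpha_p$ are conditionally independent given $z$, and Eq.~\eqref{eq:goal} follows from Lemma~\ref{lem:fresh}(b).

\emph{Case 3: $\omega=0$ and $\sigma=0$.} The event depends only on $y=y_{0,0}$, which we may take to be uniform on $[-2N,2N]\cap\Z$ by Lemma~\ref{lem:marginal}. The phase in Eq.~\eqref{eq:goal} is
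\[
g\Big(\frac{h}{D}P_0'(y)+\frac{h'}{D_i}P_j'(y)\Big).
\]
Put $\xi=h/D+h'/D_i$, and suppose first that $\xi\neq0$. If $D_i>D^{1/2}$, then $0<|\xi|\ll X^2D^{-1/2}$. If $D_i\leqslant D^{1/2}$, then $0<\|D_i\xi\|=|h|D_i/D\ll X^2D^{-1/2}$. Either way, the denominator of $\xi$ is $\gg D^{1/2}X^{-2}\geqslant X^{498}$, and it is at most $\max\{D,D_i\}\leqslant N$. The phase has degree $d-1\geqslant2$ and leading coefficient $gda\xi$, so Lemma~\ref{lem:weyl} applies with $Y=X^{400}$.

If $\xi=0$, then $j\neq0$ because the pair is not forced. The phase is then $gh(P_0'-P_j')(y)/D$, which has degree $d-2\geqslant1$. The denominator of its leading coefficient is $\gg D/X^6$ and at most $D\ll XN^{1/2}$, so Lemma~\ref{lem:weyl} again applies with $Y=X^{400}$.
\end{proof}

\begin{prop}\label{prop:generic}
With probability $1-O(1/X)$, the slopes $\alpha_0,\dots,\alpha_s$ satisfy \textnormal{\textbf{(D1)}} and \textnormal{\textbf{(D2)}} with $B\ll\eps^{-2}$.
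\end{prop}

\begin{proof}
The two conditions involve $O(Q^2+QR_0)=O(X^3)$ triples $(p,h,h')$ with $h\neq0$. By Lemma~\ref{lem:relation}, with probability $1-O(1/X)$, only forced pairs among them satisfy $\|h\alpha_0+h'\alpha_p\|\leqslant X^{-4}$. A pair with $h\neq0$ and $h'=0$ is never forced, which gives \textbf{(D1)}.

For a forced pair, one has $i\neq i_*$ and $h'=-hX^{i-i_*}$. If $i>i_*$, then $|h|<R_0/X\ll\eps^{-2}$. If $i<i_*$, then $X$ divides $h$, which leaves $O(1)$ values with $|h|<Q$. Together with the value $h=0$, this gives \textbf{(D2)}.
\end{proof}

\begin{proof}[Proof of Theorem~\textnormal{\ref{thm:main}}]
In Proposition~\ref{prop:remove}, we fix all random variables except $k$, and denote the modulus of the average over $k$ by $T$. Then
\[
|S|^{2^{J+1}}\ll\E\,T+\eps^{1/9}.
\]
By Eq.~\eqref{eq:linearized}, $T$ is the modulus of an average of the kind considered in Proposition~\ref{prop:linear}. Each $G_p$ is one of the functions $F_j$ or $\overline{F_j}$, and $G_0=F_0$. An integer $k$ is counted in $\Delta K$ only if one of the integers $y_{\sigma,\omega}+X^\mu k$ is critical. Hence $\E\,\Delta\ll\eps^{1/9}$ by Lemmas~\ref{lem:critical} and \ref{lem:marginal}. Since $f_0$ is not periodic, Lemma~\ref{lem:gowers} gives $\|\varphi_0\|_{U^{s+1}}^{2^s}\ll X^{-c'}$ for some $c'>0$. Propositions~\ref{prop:linear} and \ref{prop:generic} now yield
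\[
(\E\,T)^{2^s}\leqslant\E\,T^{2^s}\ll X^{-1}+\eps^{1/9}+\eps^{-s}X^{-c'}.
\]
None of $J$, $s$ and $c'$ depends on $\eta$, so we may choose $\eta=\min\{\frac12,c'/(s+1)\}$. The right-hand side is then $O(X^{-\eta/9})$. As $N\asymp X^L$, we conclude that $S\ll N^{-c}$ with $c=\eta/(9L\,2^{s+J+1})$.
\end{proof}

\section{Examples}\label{sec:examples}

Throughout this section, $P$ is a polynomial of degree $3$ or $4$ with $P(\N_0)\subseteq\N_0$.

\subsection{Gelfond's problem}
\begin{example}[Sum of digits]\label{ex:gelfond}
By Lemma~\ref{lem:periodic}, the function $\ee(\theta s_q(y))$ can be periodic only if $(q-1)\theta\in\Z$, and in that case it equals $\ee(\theta y)$. After splitting into residue classes modulo $24$, Theorem~\ref{thm:main} gives
\[
\sum_{n<N}\ee\big(\theta s_q(P(n))\big)\ll N^{1-c}\qquad\text{whenever }(q-1)\theta\notin\Z .
\]
Let $m\geqslant2$ and $m'=\gcd(m,q-1)$. Summing over $\theta\in\frac1m\Z/\Z$, we obtain, for every $t\in\Z$,
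\[
\#\{n<N: s_q(P(n))\equiv t \bmod m\}=\frac{m'}{m}\,\#\{n<N:P(n)\equiv t\bmod m'\}+O(N^{1-c}).
\]
This answers Gelfond's question in degrees three and four, for all $q$ and $m$. For $m'=1$, the main term is $N/m$, and the sequence $s_q(P(n))\bmod m$ is normal by Corollary~\ref{coro:normal}. By Weyl's criterion, $\theta s_q(P(n))$ is also uniformly distributed modulo $1$ for each irrational $\theta$. \exend
\end{example}

\subsection{Sequences of Rudin--Shapiro type}
\begin{example}[Binary sequences]
For $q=2$, Lemma~\ref{lem:periodic} says that $f$ is periodic only if $\widetilde f$ is identically $1$. The Thue--Morse sequence has $\widetilde f(1)=-1$, and the Rudin--Shapiro sequence has $\widetilde f(3)=-1$. Both are therefore normal along $P(n)$, and in particular along $n^3$ and $n^4$. \exend
\end{example}

\begin{example}[Spin substitutions]
Let $W$ be a $q\times q$ matrix over a finite abelian group $G$, indexed by the digits, with $W(0,0)$ the identity. By the cocycle formula of \cite[Sec.~3.4]{FM}, the spins of the corresponding substitution fixed point are $g(y)=\prod_{t\geqslant0}W(y_{t+1},y_t)$, where $y_t$ denotes the $t$th digit of $y$. This is a digital sequence with $b=2$. If $\chi\circ g$ is periodic, then Lemma~\ref{lem:periodic}(ii), applied to $y=qx+x'$, gives
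\[
\chi\big(W(0,x)\,W(x,x')\,W(x',0)\big)=\ee(\theta x)\,\ee(\theta x')
\]
for all digits $x$ and $x'$. The matrix $\chi(W)$ then has rank one. Hence $g$ is normal along $P(n)$ as soon as $\chi(W)$ has rank at least two for every non-trivial $\chi$. This applies, for instance, when $q$ is prime and $W(x,x')=\ee(xx'/q)$. \exend
\end{example}

\section{Summary and outlook}

The digits of $P(n+v+X^\mu k)$ were treated according to their position.
\begin{enumerate}
\item The digits above roughly $N^{d-2}$ are linear in $v$. They are removed by Bohr shifts that work for all $k$ at once (Proposition~\ref{prop:remove}).
\item The digits near $N^2$, which need separate treatment only for $d=4$, are removed by resampling $n$ (Proposition~\ref{prop:remove}).
\item The digits below roughly $N^2$ are linear in $k$. They are controlled by the Gowers norm of a single window (Propositions~\ref{prop:linear} and \ref{prop:generic}).
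\end{enumerate}
The resulting exponent $c$ is effective, but extremely small. For $d\geqslant5$, the middle range has about $(d-4)\log_qN$ digits, at least as many as $n$ itself, and there is no room left for resampling. Our argument says nothing about these degrees.

\begin{question}
Is the Thue--Morse sequence equidistributed along the fifth powers? A natural first step would be an analogue of Proposition~\ref{prop:linear} for quadratic phases.
\end{question}

\begin{question}
Does Theorem~\ref{thm:main} extend to digital sequences with values in a non-abelian finite group? Our proof uses commutativity when it cancels windows in pairs.
\end{question}

\end{document}
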